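\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\uR}{\underline{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\title[Cold plasma past wave breaking]{Continuation of a cold relativistic plasma past wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional relativistic Vlasov--Maxwell system with cold, that is monokinetic, data. The fluid description of such a plasma ends when the flow map folds and the density becomes infinite. We prove that if this wave breaking is simple, then the solution has a unique local continuation with several streams and a bounded electromagnetic field. The same holds for all nearby data. No symmetry, analyticity or smallness is assumed. The proof resolves the singularities of the field along two families of hypersurfaces, sheets of charge and light cones, which the particles cross transversally.
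\end{abstract}
\maketitle

\section{Introduction}

Let $f(t,x,p)$ be the distribution of a species of charged particles in $\RR^3$, moving against a fixed background of density $n_0(x)$, and let $\hat p=p/\sqrt{1+|p|^2}$. Our subject is the relativistic Vlasov--Maxwell system
\begin{equation}\label{VM}
\begin{gathered}
\partial_tf+\hat p\cdot\nabla_xf+(E+\hat p\times B)\cdot\nabla_pf=0,\qquad (\rho,j)=\int(1,\hat p)f\,dp,\\
\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \dv E=\rho-n_0,\quad \dv B=0,
\end{gathered}
\end{equation}
with the \emph{cold} initial distribution $f(0)=m(x)\delta(p-p_0(x))$.

While $f$ is carried by a smooth graph over $x$, \eqref{VM} reduces to the pressureless Euler--Maxwell system. It has been known since the work of Akhiezer--Polovin \cite{AP} and Dawson \cite{Da} that the graph can turn over in finite time. At this \emph{wave breaking} the density is infinite and the field ceases to be Lipschitz. The physical expectation is that the plasma then continues as several interpenetrating streams. There are two obstacles to proving that such a continuation exists and is determined by the data. Along the path of a particle that touches a caustic, the gradient of the field is not integrable in time. In addition, the crossing of streams radiates singularities, which act back on the plasma. Theorem~\ref{t:main} shows that the continuation nevertheless exists and is unique.

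We need two definitions. Fix a closed ball $\mathcal B\subset\RR^3$. A \emph{cold datum} is a tuple $(m,n_0,p_0,E_0,B_0)$ in the Fr\'echet space $\bigcap_NH^N(\RR^3)$ such that $m\ge0$ is supported in $\mathcal B$, $\dv E_0=m-n_0$ and $\dv B_0=0$. Particles are labelled by their initial positions $a\in\RR^3$, and $D$ denotes the derivative in $a$. Labels with $m(a)=0$ are test particles.

\begin{definition}\label{d:simple}
A cold datum \emph{breaks simply} at the time $t_*>0$ if it has a smooth solution on $[0,t_*)$ whose flow $\bar X(t,a)$ has the following properties.
\begin{enumerate}
\item For some $\alpha>0$, $\partial_t\bar X(t,\cdot)$ is bounded in $C^{1,\alpha}$. Moreover $\partial_t^3\bar X$ is bounded and $\sup|\partial_t\bar X|<1$. We write $X_*,V_*$ for the limits of $\bar X,\partial_t\bar X$ as $t\uparrow t_*$.
\item The map $X_*$ is injective.
\item The function $\det DX_*$ has a zero, and $\frac{d}{ds}\big|_{s=0}\det(DX_*+sDV_*)\neq0$ at each of its zeros.
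\end{enumerate}
\end{definition}

Thus the flow stays regular while its inverse degenerates, no two particles have met yet, and the collapse occurs in one direction at nonzero speed. Nothing is assumed about the shape of the set where $\det DX_*=0$.

For $F=(E,B)$ put $L(v)F=\sqrt{1-|v|^2}\,(E+v\times B-(v\cdot E)v)$.

\begin{definition}
A \emph{Lagrangian solution of class $\beta$} on $[0,T]$ is a map $X$ with the following properties.
\begin{enumerate}
\item $X-\mathrm{id}\in C([0,T];C^{1,\beta}(\RR^3))$, the velocity $V=\partial_tX$ is Lipschitz in $(t,a)$ with $\sup|V|<1$, and the variation of $\partial_tV(\cdot,a)$ is bounded uniformly in $a$.
\item $X(0)=\mathrm{id}$, $V(0)=\hat p_0$, and for every $a$ and almost every $t$,
\begin{equation}\label{newton}
\partial_tV(t,a)=L(V(t,a))\,F(t,X(t,a)).
\end{equation}
\end{enumerate}
Here $F$ solves Maxwell's equations with data $(E_0,B_0)$ and $(\rho,j)=X(t)_\#\big((1,V)m\,da\big)$. Its value in \eqref{newton} is given by the retarded integral \eqref{split} below, which is required to converge absolutely.
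\end{definition}

\begin{theorem}\label{t:main}
Suppose that a cold datum breaks simply at $t_*$, and let $\beta>0$ be sufficiently small. Then there are $T>t_*$ and a neighbourhood $\mathcal U$ of this datum such that every cold datum in $\mathcal U$ has exactly one Lagrangian solution of class $\beta$ on $[0,T]$. The fields are bounded, $\rho(t)\in L^1$ for almost every $t$, and
$$
f(t)=\big(X(t),V(t)/\sqrt{1-|V(t)|^2}\big)_\#(m\,da)
$$
solves \eqref{VM} in distributions. Given a zero $a_0$ of $\det DX_*$, one can choose $T$ and $\mathcal U$ so that $\det DX(T,a_0)<0$ for all these solutions.
\end{theorem}

Since $X(T)$ has degree one, the last statement implies that almost every point near $X(T,a_0)$ has at least three preimages. So these solutions do leave the fluid regime. The theorem applies in particular to arbitrary small three-dimensional electromagnetic perturbations of the following data.

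\begin{corollary}\label{c:ex}
The conclusions of Theorem~\ref{t:main} hold near each of these data.
\begin{enumerate}
\item (Spherical plasma oscillations.) The density $m=n_0$ is radial and equals $1$ near $|x|=1$, $E_0=B_0=0$, and $\hat p_0=\kappa U((|x|-1)/\kappa)\,x/|x|$. Here $U\in C_c^\infty(\RR)$, the minimum of $U'$ is less than $-1$ and is attained at a single nondegenerate point, and $\kappa>0$ is small.
\item (Dilute plasmas.) $m,n_0,E_0,B_0$ vanish and $\hat p_0=\nabla S$, where $0\ne S\in C_c^\infty$ and $|\nabla S|<1$. The lowest eigenvalue of $\nabla^2S$ attains its minimum at finitely many points and is simple there.
\end{enumerate}
\end{corollary}

In the first example the self-consistent field acts at leading order. We stress that the continuation is local in time, that collapse in two directions at once is not treated, and that we do not prove that generic large data break simply.

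Our starting point is an idea of Galkowski and Wunsch \cite{GW}, who study propagation for linear Schr\"odinger operators with a potential singular along one given hypersurface. For a trajectory transversal to the hypersurface they use the normal coordinate as the independent variable, so that the singular coefficient need only be integrable in that coordinate. We apply this to two continuous families of unknown hypersurfaces. The caustic is not one of them, because particles are tangent to it. Instead we slice the plasma into material sheets across the direction of collapse. The field of one sheet has a jump, and otherwise a gradient which is integrable in the normal coordinate. A particle at label distance $r$ from a sheet crosses it with speed comparable to $r$. Summing over sheets produces $\int dr/r$, and we pay for this logarithm with a H\"older exponent that decreases in time. Each sheet is crossed at most once, which gives the acceleration bounded variation. The radiation field is then a superposition of jumps across light cones, and particles cross these transversally as well.

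Section~\ref{s:prelim} fixes notation and treats smooth solutions. Section~\ref{s:field} describes the fields of one particle and of one sheet, and Section~\ref{s:sheets} the geometry of crossings. The main estimates are in Section~\ref{s:est}. Existence is proved in Section~\ref{s:exist}, uniqueness in Section~\ref{s:unique}, and Corollary~\ref{c:ex} in Section~\ref{s:ex}.

The existence theories for \eqref{VM} of Glassey--Strauss \cite{GS} and DiPerna--Lions \cite{DL}, and the global regularity theorem in the recent preprint \cite{OA}, require $f$ to be a function. For the one-dimensional Vlasov--Poisson system, Zheng and Majda \cite{ZM} constructed weak solutions with measure data, and these need not be unique \cite{MMZ}. The multiphasic theory of Baradat, Ertzbischoff and Han-Kwan \cite{BEH} treats Vlasov equations with measure data as long as each stream remains a graph. Criteria for breaking are given in \cite{RC}. For gravitating matter, formal expansions past the first caustic are developed in \cite{Ra,SCT}, and Bick \cite{Bi} constructs spherically symmetric Einstein--dust solutions near a prescribed caustic. We know of no earlier existence or uniqueness theorem for \eqref{VM} past wave breaking without symmetry.

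Several other ideas are borrowed. Transversality as a source of uniqueness for discontinuous differential equations appears in Bressan \cite{Br}. Integrating the retarded field along a trajectory is due to Klainerman--Staffilani \cite{KS} and Pallard \cite{Pa}, and subtracting the comoving Coulomb field is familiar from the Maxwell--Lorentz system \cite{KoS}. Estimates with a decreasing exponent go back to Bahouri--Chemin \cite{BC}. Our uniqueness proof uses an $L^2$ bound on the field as in Loeper \cite{Lo}, the second order structure as in Miot \cite{Mi}, and an overlap count as in C\'ordoba \cite{Co}.

\section{Preliminaries}\label{s:prelim}

We may decrease the exponent in Definition~\ref{d:simple}, so we assume $\alpha=3\beta/2\le1/4$. Throughout, $\gamma\in[\beta,\alpha]$, $x=(x_1,x')$, and $\ell(s)=\log(2+1/s)$. For a triple $g_-,g_0,g_+$ we write $\Delta^2g=g_++g_--2g_0$. The notation $\Delta_h^2g(a)$ refers to the triple $g(a-h),g(a),g(a+h)$.

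The norm $\|\cdot\|_{1,\gamma}$ of $C^{1,\gamma}$ is defined using increments of length at most one, so it increases with $\gamma$. Uniformly in $\gamma\in[\beta,\alpha]$, continuous functions satisfy \cite[Chapter V, \S4]{St}
\begin{equation}\label{zyg}
\|g\|_{1,\gamma}\le C\Big(\|g\|_\infty+\sup_{h\ne0}|h|^{-1-\gamma}\|\Delta_h^2g\|_\infty\Big).
\end{equation}
We fix an even function $0\le\zeta\in C_c^\infty(\{\frac12<|x|<1\})$ of integral one, and put $\zeta_\delta=\delta^{-3}\zeta(\cdot/\delta)$.

\begin{lemma}\label{l:smooth}
If a cold datum has a smooth solution on $[0,t_0]$, then so do all nearby cold data, and the solution depends continuously on the datum in every $C([0,t_0];H^N)$.
\end{lemma}

\begin{proof}
Let $p(t,x)$ be the momentum field and $u=\hat p$. Consider the system
\begin{gather*}
\partial_tp+u\cdot\nabla p=E+u\times B,\qquad\partial_tn_0=0,\\
\partial_tE+u\dv E-\curl B=-n_0u,\qquad \partial_tB+u\dv B+\curl E=0.
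\end{gather*}
Both $\rho:=\dv E+n_0$ and $\dv B$ satisfy the continuity equation, so this is the pressureless Euler--Maxwell system. For constant $u$ and $n_0=0$, the time derivative of $\frac12(|E|^2+|B|^2)-u\cdot(E\times B)$ is a divergence. This quadratic form is positive definite since $|u|<1$. The system is therefore quasilinear symmetric hyperbolic, and the assertion is the well-posedness theorem for such systems in $H^N$, $N\ge3$ \cite{Ka}.
\end{proof}

It is convenient to give the particles a past. For $t\le0$ put
$$
X(t,a)=a+g(t)\hat p_0(a)+\tfrac12g(t)^2L(\hat p_0(a))(E_0,B_0)(a),
$$
where $g\in C_c^\infty((-1,1))$, $g(t)=t$ near $0$, and $|g'|\le1$. We take $\sup|g|$ so small that these maps are diffeomorphisms and the speed stays below one. The acceleration of a smooth solution is then Lipschitz across $t=0$.

\section{On the retarded field}\label{s:field}

\subsection{The field of one particle}
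Let $Y(t)$, $t\le T'$, be a path which is constant for $t\le-1$, with $|\dot Y|\le v_0<1$ and $|\ddot Y|\le M$. Assume that $\ddot Y$ has bounded variation. We always take accelerations to be left continuous. Define the retarded time $\sigma(t,x)$ by $t-\sigma=|x-Y(\sigma)|$, and put
$$
z=x-Y(t),\quad y=x-Y(\sigma),\quad u=\dot Y(\sigma),\quad R=\min(1,|z|),\quad C_0=(1-v_0)^{-1}.
$$
Then $|z|/2\le|y|\le C_0|z|$, and $\nabla_x\sigma=-y/(|y|-y\cdot u)$ has length at most $C_0$. Along any curve $x(t)$ of speed at most $v_0$,
\begin{equation}\label{cone}
(2C_0)^{-1}\le\tfrac{d}{dt}\sigma(t,x(t))\le2C_0 .
\end{equation}
This expresses the transversality of particles to light cones.

The Li\'enard--Wiechert field of a unit charge on $Y$ is $K(y-|y|u,u)+H(y,u)\ddot Y(\sigma)$ \cite[\S14.1]{Ja}. Here $H$ is smooth for $y\ne0$, $|u|<1$ and homogeneous of degree $-1$ in $y$, and
$$
K(z,v)=\frac{(1-|v|^2)\,(z,\ v\times z)}{4\pi(|z|^2-|v\times z|^2)^{3/2}}
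$$
is the field of a uniformly moving charge. We write the Li\'enard--Wiechert field as $K(z,\dot Y(t))+W$, where
\begin{equation}\label{W}
\begin{gathered}
W=W^1+H\ddot Y(\sigma),\qquad W^1=K(z+e,u)-K(z,\dot Y(t)),\\
e=Y(t)-Y(\sigma)-(t-\sigma)u .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:particle}
We have $|H|\le C/R$ with $C$ independent of $M$, and
$$
|W^1|\le C_MR^{-1},\qquad|\nabla_{t,x}W^1|+|\nabla_{t,x}H|\le C_MR^{-2}.
$$
Fix $t$, and suppose that $|x_\pm-x_0|\le\delta$ and $R=R(t,x_0)\ge4C_0\delta$. Let $\Theta$ be the mass of $|d\ddot Y|$ on the interval $\{|s-\sigma(t,x_0)|\le C_0\delta\}$. This interval lies in $(-\infty,t-R/4]$, and
\begin{gather}
|W_\pm-W_0|\le C_M\delta R^{-2}+C\Theta R^{-1},\label{W1}\\
|\Delta^2W-H_0\Delta^2[\ddot Y(\sigma)]|\le C_M\big(\delta^2R^{-3}+(|\Delta^2x|+\delta\Theta)R^{-2}\big).\label{W2}
\end{gather}
\end{lemma}

\begin{proof}
The lengths of $z$, $y$ and $z+e=y-|y|u$ are comparable. Also $|e|\le M|y|^2$, $|u-\dot Y(t)|\le M|y|$, $|\nabla_{t,x}e|\le C_M|y|$, and $y,u,\dot Y(t)$ are Lipschitz in $(t,x)$. The first assertions and \eqref{W1} follow by homogeneity. The location of the interval follows from $t-\sigma\ge R/2$.

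Next,
$$
\nabla_xW^1=\big[\nabla K(z+e,u)-\nabla K(z,\dot Y(t))\big]+\big[(\partial_vK-|y|\nabla K)(z+e,u)\,\ddot Y(\sigma)\big]\otimes\nabla_x\sigma .
$$
The first bracket has the form of $W^1$ with $\nabla K$ in place of $K$. Hence $\nabla_xW^1=g_1+g_2\ddot Y(\sigma)$ with $|g_i|\le C_MR^{-2}$ and $|\nabla_xg_i|\le C_MR^{-3}$. By the chain rule, $\nabla_xH$ has the same form. On $\{|x-x_0|\le\delta\}$ both gradients therefore oscillate by at most $C_M(\delta R^{-3}+\Theta R^{-2})$. So $\Delta^2W^1$ and $\Delta^2H$ are bounded by the right side of \eqref{W2}. Finally, apply the identity
\begin{equation}\label{leib}
\Delta^2(Hg)=H_0\Delta^2g+(\Delta^2H)g_0+\sum_\pm(H_\pm-H_0)(g_\pm-g_0)
\end{equation}
with $g=\ddot Y(\sigma)$.
\end{proof}

A subscript $b$ will refer to the path $Y=X(\cdot,b)$. By linearity and uniqueness for Maxwell's equations, the field of the plasma is
\begin{equation}\label{split}
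\begin{gathered}
F=F^{\rm in}+F^K+F^W,\\
F^K(t,x)=\int K(x-X(t,b),V(t,b))\,m(b)\,db,\qquad F^W(t,x)=\int W_b(t,x)\,m(b)\,db .
\end{gathered}
\end{equation}
Here $F^{\rm in}$ is the smooth solution with charge $-n_0$ and no current whose initial value is $(E_0,B_0)$ minus the retarded field of the past chosen in Section~\ref{s:prelim}. It depends only on the datum. For a smooth solution both sides of \eqref{split} are continuous, so they agree everywhere.

\subsection{The field of one sheet}
The next lemma is a version of the classical estimates for single layer potentials.

\begin{lemma}\label{l:layer}
Let $\phi\in C^{1,\gamma}(\RR^2)$ and $\omega,v\in C^\gamma(\RR^2)$, with $\omega$ compactly supported and $|v|\le v_0$. Put
$$
\Phi(x)=\int K\big(x-(\phi(w),w),v(w)\big)\,\omega(w)\,dw,\qquad Z(x)=x_1-\phi(x').
$$
There is a function $\Gamma(x')$, equal to $\omega$ times a smooth function of $(\nabla\phi,v)$, for which the following holds at all points where the integral converges absolutely. We have $|\Phi|\le C$, and $|\nabla^k\Phi|\le C|Z|^{\gamma-k}$ for $k=1,2$ and $Z\ne0$. If $|x_\pm-x_0|\le\delta$ and $Z_\delta=\delta+|Z(x_0)|$, then
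\begin{align}
\Phi_\pm-\Phi_0&=\Gamma(x_0')(\sgn Z_\pm-\sgn Z_0)+O(\delta Z_\delta^{\gamma-1}),\label{S1}\\
\Delta^2\Phi&=\Gamma(x_0')\,\Delta^2\sgn Z+O\big(\delta^2Z_\delta^{\gamma-2}+|\Delta^2x|Z_\delta^{\gamma-1}\big).\label{S2}
\end{align}
The constants depend only on $\beta$, $v_0$, the norms of $\phi,\omega,v$, and the size of the support of $\omega$.
\end{lemma}

\begin{proof}
The kernel $K(\cdot,v)$ is obtained from the Coulomb kernel by linear changes of its argument and its value. A uniformly charged plane has a constant field on each side. Hence, for $k=1,2$, the integral of $\nabla^kK(\cdot,v)$ over any plane missing the origin is zero.

We may thus subtract from $\nabla^k\Phi(x)$ the same integral with $\omega,v$ frozen at $x'$ and $\phi$ replaced by its tangent plane at $x'$. Points over $w$ between the two graphs are at distance at least $c(|Z|+|w-x'|)$ from $x$. Therefore
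$$
|\nabla^k\Phi(x)|\le C\int\frac{|w-x'|^\gamma\,dw}{(|Z|+|w-x'|)^{2+k}}\le C|Z|^{\gamma-k}.
$$
Two points at distance $s$ on the same side of the graph can be joined by moving both vertically away from it by $Cs$ and then using a segment. It follows that $\Phi$ is $C^\gamma$ on each side. It is bounded on $|Z|\ge1$, and so everywhere.

Substitute $x'-sw$ for $w$ in $\Phi(\phi(x')+s,x')-\Phi(\phi(x')-s,x')$. The integrand becomes $O((1+|w|)^{-3})$. As $s\downarrow0$ the difference tends to
$$
2\Gamma(x'):=\omega\int\big[K((1+\nabla\phi\cdot w,w),v)-K((-1+\nabla\phi\cdot w,w),v)\big]dw,
$$
with $\omega,\nabla\phi,v$ evaluated at $x'$. Thus $\Phi-\Gamma\sgn Z$ extends to a $C^\gamma$ function on $\RR^3$. If the integral converges absolutely at a point of the graph, it equals both one-sided limits by dominated convergence, so such points need no separate treatment.

If $|Z(x_0)|\le C\delta$, this H\"older bound gives \eqref{S1} and \eqref{S2}. Otherwise the three signs agree, and we use Taylor's formula.
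\end{proof}

\section{Sheets and their crossings}\label{s:sheets}

We use two small parameters. The first, $\eta\le1$, depends on the reference solution and is fixed in \S\ref{ss:patch}. The second, $\e$, is chosen afterwards. Put $t_0=t_*-\e$ and $T=t_*+\e$.

By Definition~\ref{d:simple}, interpolation and Lemma~\ref{l:smooth}, there are $v_0<1$ and $M_0\ge\Lip V_*+1$, independent of $\e$, with the following property. If $\e$ is small and the datum lies in a small neighbourhood $\mathcal U$, depending on $\e$, then the smooth solution exists up to $t_0$, and
\begin{equation}\label{past}
\begin{gathered}
|V|\le v_0-\eta,\qquad\|V(t)\|_{1,\alpha}+|\partial_tV|+|\partial_t^2V|\le M_0\qquad(t\le t_0),\\
\|X(t_0)-X_*\|_{1,\alpha}\le M_0\e,\qquad\Lip(V(t_0)-V_*)\le\eta/4,\\
\|m\|_{C^1}+\|F^{\rm in}\|_{C^2([0,T]\times\RR^3)}\le M_0 .
\end{gathered}
\end{equation}
Fix such a datum. Note that $X(t_0)$ is a diffeomorphism.

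\begin{definition}
Let $M\ge M_0$. An \emph{$M$-motion} is a continuation $X$ of this flow to a time $T'\in[t_0,T]$ such that
\begin{itemize}
\item $V=\partial_tX$ is $M$-Lipschitz in each of $t$ and $a$, and $|V|\le v_0$;
\item for every $a$, $A_a=\partial_tV(\cdot,a)$ has variation at most $M$ on $[t_0,T']$;
\item $\|X(t)-X_*\|_{1,\beta}\le\eta$ for $t\in[t_0,T']$.
\end{itemize}
It satisfies $(\mathrm T_\delta)$ if
$$
|(V(t)-V_*)(a)-(V(t)-V_*)(b)|\le\eta|a-b|\qquad\text{for } t\in[t_0,T'],\ |a-b|\ge\delta,
$$
and it is \emph{transversal} if it satisfies $(\mathrm T_0)$.
\end{definition}

These conditions are convex, and a motion need not solve any equation. A motion is $C^1$, and $DX$ is Lipschitz in $t$. From now on $t\ge t_0$. Constants $c,C,\delta_0$ may depend on the reference solution, $\beta$, $v_0$ and $M_0$, and constants $C_M$ also on $M$. None depends on $\e$.

\subsection{Local coordinates}\label{ss:patch}
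Let $a_0\in\mathcal B$. By Definition~\ref{d:simple}(3), $DX_*(a_0)$ has rank at least two. Translate and rotate labels and positions so that $a_0=X_*(a_0)=0$ and $DX_*(0)=\operatorname{diag}(\mu_0,P)$, with $P$ an invertible $2\times2$ matrix. We call the patch around $a_0$ \emph{regular} if $\mu_0\ne0$, and \emph{singular} otherwise. In the singular case, Definition~\ref{d:simple}(3) says that $\mu_1:=\partial_{a_1}V_{*,1}(0)\ne0$.

Let $\eta_1$ be small in terms of $DX_*(0)$ and $DV_*(0)$. Choose $\varrho_0\le1/2$ so that $DX_*$ and $DV_*$ oscillate by at most $\eta_1$ on $\{|a_1|,|a'|<\varrho_0\}$, and require $\eta\le\eta_1\varrho_0$. For any motion and $|\theta|<\varrho_0$, the map $a'\mapsto X'(t,\theta,a')$ is then a bi-Lipschitz diffeomorphism of $\{|a'|<\varrho_0\}$ onto a set containing a fixed disc $\mathcal D$ about $0$. Choose $\varrho<\varrho_0/3$ so that $X'(t,a)\in\frac12\mathcal D$ for $|a|<3\varrho$.

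Finitely many of the balls $\{|a|<\varrho\}$ cover $\mathcal B$. We split $m$ by a smooth partition of unity. Since \eqref{split} is linear in $m$, we estimate one piece at a time and still call it $m$. The map $X_*$ is injective and proper. After decreasing $\eta$, we therefore have $|X(t,a)-X(t,b)|\ge c$ for $|a|\ge2\varrho$ and $|b|\le\varrho$. Near such a particle $a$, the field $F^K$ of the patch is smooth in $x$ and Lipschitz in $t$, and it trivially satisfies the estimates below. When discussing sheets we thus assume $|a|<2\varrho$, and we consider increments of length $\delta\le\delta_0\le\varrho/3$.

The \emph{sheet} $\theta$ is the image of $\{b_1=\theta\}$ under $X(t)$. Over $\mathcal D$ it is a graph, and $F^K=\int\Phi_\theta\,d\theta$, where $\Phi_\theta$ is as in Lemma~\ref{l:layer}. (We extend $\phi$ and $v$ by a cutoff equal to $1$ on $\frac34\mathcal D$.) The constants in that lemma are $C_M$, but $|\Gamma|\le C$.

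For $|a|<3\varrho$, let $b_\theta=b_\theta(t,a)$ be the label on the sheet $\theta$ with $X'(t,b_\theta)=X'(t,a)$. The normal coordinate of the particle $a$ relative to this sheet, and its label distance from the sheet, are
$$
Z(t,a,\theta)=X_1(t,a)-X_1(t,b_\theta),\qquad r=a_1-\theta .
$$
Let $\nu(t,a)$ be the vector with first component $1$ which is orthogonal to $\partial_{a_2}X$ and $\partial_{a_3}X$, and put $\mu=\nu\cdot\partial_{a_1}X$. Both are smooth functions of $DX$. We have $DX^{\mathsf T}\nu=\mu e_1$, and $\mu$ vanishes exactly where $\det DX$ does. The jump $\Gamma$ at $X'(t,a)$ is $m(b_\theta)$ times a smooth function of $(DX,V)(t,b_\theta)$.

\begin{lemma}\label{l:geom}
For an $M$-motion,
\begin{equation}\label{foot}
|r|\le|a-b_\theta|\le2|r|,\qquad|\nabla_ab_\theta|\le C,\qquad|\partial_tb_\theta|\le C_M|r|.
\end{equation}
At any time when $\|X(t)-X_*\|_{1,\gamma}\le1$,
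\begin{equation}\label{Z}
Z=\mu(t,a)r+O(|r|^{1+\gamma}),\qquad\nabla_aZ=\mu(t,a)e_1+O(|r|^\gamma).
\end{equation}
In a regular patch $|Z|\ge c|r|$ and $|\mu|\ge c$. In a singular patch $(\mathrm T_\delta)$ implies
\begin{equation}\label{trans}
\partial_tZ/(\mu_1r)\ge1/2\qquad\text{for }|r|\ge\delta,\ r\ne0,
\end{equation}
and $(\mathrm T_0)$ implies $|\mu(t,a)-\mu(s,a)|\ge c|t-s|$.
\end{lemma}

\begin{proof}
The equation for $b_\theta$ gives $|a'-b_\theta'|=O(\eta_1|r|)$. Implicit differentiation gives the rest of \eqref{foot}, and also
$$
\nabla_aZ=DX(t,a)^{\mathsf T}\nu(t,b_\theta),\qquad\partial_tZ=\nu(t,b_\theta)\cdot(V(t,a)-V(t,b_\theta)).
$$
Since $Z=\nu(t,a)\cdot(X(t,a)-X(t,b_\theta))$, Taylor's formula and the H\"older continuity of $\nu$ prove \eqref{Z}.

Next, $\nu=e_1+O(\eta_1)$ and $Z=(\mu_0+O(\eta_1))r$. Under $(\mathrm T_\delta)$ we have $\partial_tZ=(\mu_1+O(\eta_1))r$ for $|r|\ge\delta$. The constants in these $O(\eta_1)$ terms depend only on $DX_*(0)$ and $DV_*(0)$, so the bounds on $Z$ follow. The bounds on $\mu$ follow by letting $r\to0$ in $Z/r$.
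\end{proof}

\subsection{Crossing times and volumes}
Every motion satisfies $|X(t)-X_*|\le C\e$. Since $X_*$ is injective and proper, there is $r_*=r_*(\e)$, tending to $0$ with $\e$, such that $Z=0$ implies $|r|\le r_*$.

The next lemma says that neighbouring particles cross a sheet at closer times than \eqref{trans} alone would give.

\begin{lemma}\label{l:I}
Assume $(\mathrm T_{2\delta})$, $|h|=\delta\le\delta_0$ and $|r|\ge3\delta$. Let $I_\theta$ be the set of $t\in[t_0,T']$ for which $Z(t,\cdot,\theta)$ vanishes somewhere on the segment $[a-h,a+h]$. Then $I_\theta$ is a closed interval not containing $t_0$. It is empty unless the patch is singular and $|r|\le2r_*$. If $\|X(s)-X_*\|_{1,\gamma}\le1$ for $s\in[t_0,t]$, then
$$
|I_\theta\cap[t_0,t]|\le C\delta|r|^{\gamma-1}.
$$
\end{lemma}

\begin{proof}
Along the segment, the label distance to the sheet keeps its sign and lies between $\frac23|r|$ and $\frac43|r|$. In a singular patch, \eqref{trans} shows that the maximum and the minimum of $Z$ on the segment are strictly monotone in $t$, in the same direction. Together with the injectivity of $X(t_0)$, this proves the first assertions.

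At a time in $I_\theta\cap[t_0,t]$, the first formula in \eqref{Z} gives $|\mu|\le C|r|^\gamma$ at one point of the segment, and hence on all of it. The second formula then gives $|Z|\le C\delta|r|^\gamma$ on the segment. Now use \eqref{trans}.
\end{proof}

For a label $a$ and a closed interval $J\subset[t_0,T']$, put
$$
R=\min(1,|X(t,a)-X(t,b)|),\qquad\uR=\min_{t\in J}R,\qquad dm=m(b)\,db .
$$
Both $R$ and $\uR$ are symmetric in $a,b$. Integration over each sheet gives, for all $t,x$ and $s>0$,
\begin{equation}\label{slice}
\int_{|x-X(t,b)|\le s}|x-X(t,b)|^{-1}dm\le Cs .
\end{equation}

\begin{lemma}\label{l:vol}
Assume $(\mathrm T_{2\delta})$, and let $s\ge\delta$ and $k(s)=\min(|J|,s\ell(s))$. Then
\begin{gather*}
|\{(t,\theta):t\in J,\ |Z|\le s\}|\le Ck(s),\qquad\int_J\int_{R\le s}R^{-1}dm\,dt\le Csk(s),\\
\int_{\uR\le s}dm\le Cs^2\ell(s).
\end{gather*}
\end{lemma}

\begin{proof}
We may assume that $s$ is small. The sheets with $|r|\le2s$ contribute at most $Cs$ to the first quantity. For the others, in a singular patch, we use $Z$ as the independent variable in place of $t$. By \eqref{trans} they contribute at most $\int_{2s}^1Cs\,dr/r$. In a regular patch $|Z|\le s$ forces $|r|\le Cs$. The bound $C|J|$ is trivial.

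A sheet contributes at most $Cs$ to the inner integral in the second quantity, and contributes nothing unless $|Z|\le Cs$. This proves the second bound.

If $|J|\le s$, the third bound follows from \eqref{slice} at one time. Otherwise $\uR\le s$ implies $R\le3s$ on a subinterval of $J$ of length $s$, and it follows from the second bound.
\end{proof}

Summing over dyadic $s$ we obtain, with $t$ ranging over $J$ and $\delta\le s\le1$,
\begin{align}
\iint(\delta+|Z|)^{\beta-1}d\theta\,dt&\le C|J|^{\beta/2},&\iint(\delta+|Z|)^{\gamma-2}d\theta\,dt&\le C\delta^{\gamma-1}\ell(\delta),\label{iZ}\\
\iint(\delta+R)^{-2}dm\,dt&\le C|J|^{1/2},&\iint(\delta+R)^{-3}dm\,dt&\le C\ell(\delta)^2,\label{iR}\\
\int_{\uR\le s}(\delta+\uR)^{-1}dm&\le Cs^{1/2},&\int(\delta+\uR)^{-2}dm&\le C\ell(\delta)^2.\label{iU}
\end{align}
For a transversal motion we may let $\delta\to0$ in the left column. In particular, for every $a$ the integrals \eqref{split} then converge absolutely at $X(t,a)$ for almost every $t$.

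\section{Estimates along trajectories}\label{s:est}

By Lemmas~\ref{l:particle} and~\ref{l:layer} and \eqref{slice}, every $M$-motion satisfies
\begin{equation}\label{bdd}
|F^K|+|F^W|\le C_M
\end{equation}
wherever the integrals converge absolutely. Suprema over $x$ below are taken over such points. Put
$$
G(t,a)=L(V(t,a))F(t,X(t,a)),\qquad Q(t,a)=\int_{t_0}^tG(s,a)\,ds .
$$

\subsection{First differences}
The next lemma has two constants $M,M'$ because it is used for uniqueness as well as for existence.

\begin{lemma}\label{l:first}
Let $X$ be an $M'$-motion whose restriction to $t\le t'$ is an $M$-motion, and let $J=[t',T']$. Suppose that each $G(\cdot,a)$ is defined almost everywhere. Let $|h|=\delta$, and assume $(\mathrm T_{2\delta})$ if $\delta<\delta_0$. Then
$$
\int_J|G(t,a+h)-G(t,a)|\,dt\le\delta\big(C_M\e^{1/2}+Cr_*^\beta+C_{M'}|J|^{\beta/2}\big).
$$
\end{lemma}

\begin{proof}
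For $\delta\ge\delta_0$ this follows from \eqref{bdd}, so let $\delta<\delta_0$. The increments of $L(V)$ and $F^{\rm in}$ contribute $C_{M'}\delta|J|$.

For $F^K$ we use \eqref{S1} with $\gamma=\beta$. By \eqref{iZ} the error term contributes $C_{M'}\delta|J|^{\beta/2}$. The jump term contributes $C\delta|J|$ for $|r|\le3\delta$. For $|r|\ge3\delta$ it contributes at most $C\int|I_\theta|\,d\theta\le C\delta r_*^\beta$, by Lemma~\ref{l:I}.

For $F^W$ it suffices to prove
\begin{equation}\label{modW}
\int_J\sup_{|x-X(t,a)|\le\delta}|F^W(t,x)-F^W(t,X(t,a))|\,dt\le\delta\big(C_M\e^{1/2}+C_{M'}|J|^{1/2}\big)
\end{equation}
and to apply it with $C\delta$ in place of $\delta$. The labels with $R\le4C_0\delta$ contribute $C_{M'}\delta|J|$, by \eqref{slice}. For the others we use \eqref{W1}. Its first term is handled by \eqref{iR}. Its second term is at most $C\Theta_b(t)/(\delta+\uR)$.

By \eqref{cone}, each unit of mass of $|dA_b|$ contributes at most $C\delta$ to $\int_J\Theta_b\,dt$. We split $|dA_b|$ into three parts. The part before $t_0$ has density at most $M_0$, so it contributes $C\delta|J|$. The part on $[t_0,t')$ has mass at most $M$, and by Lemma~\ref{l:particle} it enters $\Theta_b$ only if $R\le8\e$. The remaining part has mass at most $M'$ and enters only if $R\le4|J|$. Now \eqref{iU} gives \eqref{modW}.
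\end{proof}

\begin{lemma}\label{l:mod}
For a transversal $M$-motion and all $\delta>0$,
\begin{equation}\label{mod}
\int_{t_0}^{T'}\sup_{|x-X(t,a)|\le\delta}|F(t,x)-F(t,X(t,a))|\,dt\le C_M\delta\ell(\delta),
\end{equation}
and the same holds for $F^K$. The variation of $G(\cdot,a)$, over the times in $[t_0,T']$ at which it is defined, is at most $C_M(\e^{\beta/2}+r_*)$.
\end{lemma}

\begin{proof}
The jump term in \eqref{S1} vanishes unless $|Z|\le C\delta$. So \eqref{mod} follows from Lemma~\ref{l:vol}, \eqref{iZ} and \eqref{modW}, or from \eqref{bdd} if $\delta\ge\delta_0$.

While $Z\ne0$, the time derivative of $\Phi_\theta(t,X(t,a))$ is
$$
\nabla\Phi_\theta\cdot(V(a)-V(b_\theta))+\int_{b_1=\theta}\big[\nabla K\cdot(V(b_\theta)-V(b))+\partial_vK\,A_b\big]m(b)\,db' .
$$
Since $|X(a)-X(b)|\ge c(|Z|+|b-b_\theta|)$, this is at most $C_M(|Z|^{\beta-1}+\ell(|Z|))\le C_M|Z|^{\beta-1}$. For $r\neq0$ the function $Z$ vanishes at most once, and only if $|r|\le r_*$. Such a zero adds at most $C_M$ to the variation. By \eqref{iZ}, the variation of $F^K$ along the trajectory obeys the stated bound.

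For $m$-almost every $b$ we have $\uR>0$. By Lemma~\ref{l:particle}, the variation of $W_b(t,X(t,a))$ is then at most $C_M\int R^{-2}dt$ plus $C/\uR$ times the variation of $A_b$ over the retarded times. The latter variation is at most $C\e+M1_{\{\uR\le4\e\}}$. By \eqref{iR} and \eqref{iU}, $F^W$ has variation at most $C_M\e^{1/2}$ along the trajectory. Finally $F^{\rm in}$ and $L(V)$ are Lipschitz in $t$.
\end{proof}

\subsection{Second differences}
Let $\gamma(t)$ be the affine function with $\gamma(t_0)=\alpha$ and $\gamma(T)=5\beta/4$. Its slope is $-\beta/(8\e)$, so
\begin{equation}\label{loss}
\int_{t_0}^t\delta^{\gamma(s)}\ell(\delta)\,ds\le C\e\,\delta^{\gamma(t)}\qquad(\delta\le1/2).
\end{equation}
The following is the main estimate. Its last hypothesis says that the equation of motion holds up to an error $\delta$.

\begin{proposition}\label{p:second}
Let $X$ be a transversal $M$-motion and $|h|=\delta\le\delta_0$. Suppose that for all labels and all $t\in[t_0,T']$,
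\begin{gather*}
\|X(t)-X_*\|_{1,\gamma(t)}\le1,\qquad\int_{t_0}^t|\Delta_h^2V|\,ds\le\delta^{1+\gamma(t)},\\
|V(t)-V(t_0)-Q(t)|\le\delta .
\end{gather*}
Then
$$
\int_{t_0}^t|\Delta_h^2Q(s,a)|\,ds\le C_M(\e+\delta^{\beta/2})\,\delta^{1+\gamma(t)} .
$$
\end{proposition}

\begin{proof}
In this proof constants depend on $M$, $\ell=\ell(\delta)$, and $J=[t_0,T']$. Triples refer to the particles $a_i=a+ih$, $i=0,\pm1$, with positions $x_i(s)=X(s,a_i)$. We show that
\begin{equation}\label{goal}
|\Delta_h^2Q(t,a)|\le C\delta^{1+\gamma(t)}\ell+k(t),\qquad\text{where}\quad\int_Jk\,dt\le C\delta^{1+2\beta}.
\end{equation}
Since $2\beta-\alpha=\beta/2$, the proposition then follows from \eqref{loss}.

Fix $t$, and put $\gamma=\gamma(t)$ and $w(s)=L(V(s,a))$. The weight $w$ is bounded and Lipschitz. On $[t_0,t]$ we have $|x_\pm-x_0|\le C\delta$ and $|\Delta^2x|\le C\delta^{1+\gamma}$. By \eqref{leib}, \eqref{mod} and the hypothesis on $\Delta^2_hV$,
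$$
\Delta_h^2Q(t,a)=\int_{t_0}^tw\,(\Delta^2F^K+\Delta^2F^W)\,ds+O(\delta^{1+\gamma}).
$$
Insert \eqref{S2} in $\Delta^2F^K$. By \eqref{iZ} the error terms contribute $C\delta^{1+\gamma}\ell$. What remains of $F^K$ is
\begin{equation}\label{jump}
\int_{t_0}^t\int w\,\Gamma\,\Delta^2\sgn Z\,d\theta\,ds .
\end{equation}

\emph{Step 1: sheets with $|r|\le3\delta$.} Replacing $\Gamma$ by its value at $\theta=a_1$ costs $C\delta^{1+\gamma}$. By \eqref{Z}, $Z_i=(r+ih_1)(\mu(s,a)+O(\delta^\gamma))$. If $|\mu(s,a)|>C\delta^\gamma$, then $\sgn Z_i=\sgn\mu\,\sgn(r+ih_1)$. Since
$$
\int_{-3\delta}^{3\delta}\sgn(r+ih_1)\,dr=2ih_1
$$
is linear in $i$, such times contribute nothing. By Lemma~\ref{l:geom} the other times have measure at most $C\delta^\gamma$. They contribute $C\delta^{1+\gamma}$.

\emph{Step 2: sheets with $|r|\ge3\delta$.} The integrand of \eqref{jump} vanishes for $s\notin I_\theta$. The sheets with $t\in I_\theta$ contribute at most $k_1(t)=C\int|I_\theta|1_{I_\theta}(t)\,d\theta$. By Lemma~\ref{l:I} with exponent $\beta$,
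$$
\int_Jk_1\,dt\le C\int_\delta^1\delta^2r^{2\beta-2}dr\le C\delta^{1+2\beta}.
$$

For every other contributing sheet, $I=I_\theta$ lies in $(t_0,t)$ and $|I|\le C\delta|r|^{\gamma-1}$. Each $Z_i$ has exactly one zero $\tau_i$, and $\tau_i\in I$. Since $|r||I|\le C\delta$, \eqref{foot} shows that the labels $b_\theta(s,a_i)$, $s\in I$, lie within $C\delta$ of each other. Hence $w\Gamma$ oscillates on $I$ by at most $C(|I|+\delta^\gamma)$, and
\begin{equation}\label{onesheet}
\Big|\int_Iw\,\Gamma\,\Delta^2\sgn Z\,ds\Big|\le C|\Delta^2\tau|+C|I|(|I|+\delta^\gamma).
\end{equation}

To estimate $\Delta^2\tau$, put $b^i=b_\theta(\tau_i,a_i)$, so that $X(\tau_i,a_i)=X(\tau_i,b^i)$. Let $\xi(s)=X(s,a)-X(s,b^0)$. Then $\xi(\tau_0)=0$ and $|\dot\xi|\le C|r|$, so $|\xi|\le C\delta$ on $I$. These two particles therefore feel nearly the same field. By the last hypothesis and \eqref{mod}, for $s\in I$,
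$$
|\dot\xi(s)-\dot\xi(\tau_0)|\le4\delta+\int_I|G(\cdot,a)-G(\cdot,b^0)|\le4\delta+C\delta\ell+C|r||I|\le C\delta\ell .
$$
Expanding the identity $X(\tau_\pm,a_\pm)=X(\tau_\pm,b^\pm)$ now gives
$$
\dot\xi(\tau_0)(\tau_\pm-\tau_0)\pm DX(\tau_0,a)h-DX(\tau_0,b^0)(b^\pm-b^0)=O(\delta^{1+\gamma}+\delta\ell|I|).
$$
Take the scalar product with $\nu(\tau_0,b^0)$. This removes the third term, because $b^\pm$ and $b^0$ lie on the same sheet. Adding the two equations removes the second term. Since $|\nu\cdot\dot\xi(\tau_0)|=|\partial_tZ|\ge c|r|$, we obtain
$$
|\Delta^2\tau|\le C\big(\delta^{1+\gamma}|r|^{-1}+\delta^2\ell\,|r|^{\gamma-2}\big).
$$
Thus the integral of \eqref{onesheet} over $3\delta\le|r|\le1$ is at most $C\delta^{1+\gamma}\ell$.

\emph{Step 3: radiation from close encounters.} Let $C_1$ be large. The labels with $\uR\le C_1\delta$ have mass at most $C\delta^2\ell$. For them we use $|W_b|\le C/R$ for each particle $a_i$ separately, and we split according to whether $R\le\delta^{2/3}$. By Lemma~\ref{l:vol} both parts contribute at most $C\delta^{4/3}\ell$. This is at most $C\delta^{1+\gamma}$, since $\gamma\le1/4$.

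\emph{Step 4: light cones.} For $\uR\ge C_1\delta$ we use \eqref{W2}, with $C\delta$ in place of $\delta$. We have $\int_J\Theta_b\,dt\le C\delta$. By \eqref{iR} and \eqref{iU}, the right side of \eqref{W2} therefore contributes $C(\delta^2\ell^2+\delta^{1+\gamma})$.

Put $\sigma_i(s)=\sigma_b(s,x_i(s))$. Since $A_b(\sigma)=\int1_{\{u<\sigma\}}dA_b(u)$, the remaining term for the label $b$ is
\begin{equation}\label{cones}
\int\Big(\int_{t_0}^twH_0\,\Delta^21_{\{u<\sigma_i(s)\}}\,ds\Big)dA_b(u).
\end{equation}
The weight $wH_0$ is bounded by $C/\uR$ and has Lipschitz constant at most $C/\uR^2$. The inner integrand vanishes outside $\{s:|\sigma_0(s)-u|\le C\delta\}$. By \eqref{cone} this is an interval of length at most $C\delta$.

The values of $u$ for which this interval contains $t_0$ or $t$ contribute at most $C\delta(\Theta_b(t_0)+\Theta_b(t))/\uR$. Let $k_2(t)$ be the integral of this quantity against $dm$. By \eqref{past}, $\Theta_b(t_0)\le C\delta$. Hence $\int_Jk_2\,dt\le C\delta^2$.

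For every other contributing $u$, the particle $a_i$ meets the forward light cone of $(u,X(u,b))$ at a time $\tau_i$ in this interval, that is,
$$
\tau_i-u=|x_i(\tau_i)-X(u,b)| .
$$
As $V$ is Lipschitz,
$$
x_\pm(\tau_\pm)-x_0(\tau_0)=(x_\pm-x_0)(\tau_0)+\dot x_0(\tau_0)(\tau_\pm-\tau_0)+O(\delta^2).
$$
Let $n$ be the unit vector from $X(u,b)$ to $x_0(\tau_0)$. Expanding the distance and adding the two equations gives
$$
(1-n\cdot\dot x_0(\tau_0))\,\Delta^2\tau=n\cdot\Delta^2x(\tau_0)+O(\delta^2/\uR).
$$
The factor on the left is at least $1-v_0$. As in \eqref{onesheet}, the inner integral in \eqref{cones} is then at most $C(\delta^{1+\gamma}/\uR+\delta^2/\uR^2)$. The mass of $|dA_b|$ is bounded, so by \eqref{iU} these terms contribute $C(\delta^{1+\gamma}+\delta^2\ell^2)$. This proves \eqref{goal} with $k=k_1+k_2$.
\end{proof}

\section{Existence}\label{s:exist}

The smooth flow up to $t_0$ is an $M_0$-motion, so $|G(t_0,\cdot)|\le C_{M_0}$. Fix $M=M_0+C_{M_0}+1$. For small $\kappa>0$ we continue the flow by
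\begin{equation}\label{scheme}
V^\kappa(t)=V(t_0)+\zeta_\kappa*Q^\kappa(t-\kappa^2).
\end{equation}
Here the convolution is in $a$, and $Q^\kappa$ is computed from $X^\kappa$ and is zero for $t\le t_0$. Because of the delay, the motion up to $T'$ determines the motion up to $T'+\kappa^2$.

\begin{lemma}\label{l:scheme}
If $\e$ is small, then for all small $\kappa$, \eqref{scheme} defines an $M$-motion up to $T$. For $t\in[t_0,T]$ and all $a,h$,
\begin{equation}\label{boot}
\begin{gathered}
|V^\kappa|\le v_0-\eta/2,\qquad\Lip(V^\kappa(t)-V_*)\le\eta/2,\\
\int_{t_0}^t|\Delta_h^2V^\kappa|\,ds\le|h|^{1+\gamma(t)},\qquad\|X^\kappa(t)-X_*\|_{1,\gamma(t)}\le\eta/2 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The assertion holds up to $t_0$ by \eqref{past}. Suppose that it holds up to $T'$, and drop the superscripts. We prove it up to $\min(T,T'+\kappa^2)$.

If $\e$ is small, Lemma~\ref{l:first} with $t'=t_0$ and $M'=M$ gives $\Lip Q(t)\le\eta/4$. Lemma~\ref{l:mod} bounds the variation of $G(\cdot,a)$ by $1$, so $|G|\le C_{M_0}+1$. The new acceleration drops to zero at $t_0$, and after $t_0+\kappa^2$ it equals $\zeta_\kappa*G(t-\kappa^2)$. Its size and its variation are therefore at most $M$. Together with \eqref{past}, this gives the first line of \eqref{boot}.

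On $[t_0,T']$ we have $|V-V(t_0)-Q|\le\eta\kappa/4+M\kappa^2\le\kappa/2$. So Proposition~\ref{p:second} applies when $\kappa/2\le|h|\le\min(\delta_0,\e^{1/2})$. For larger $h$ we use $\int|Q|\,ds\le C_M\e^2$ instead. In both cases
\begin{equation}\label{Q2}
\int_{t_0}^t|\Delta_h^2Q|\,ds\le C_M\e^{\beta/4}|h|^{1+\gamma(t)}\qquad(|h|\ge\kappa/2).
\end{equation}
The same bound holds for $\zeta_\kappa*Q$. Since $\zeta$ is even and supported in an annulus, we may also apply \eqref{Q2} in the identity
$$
D^2(\zeta_\kappa*Q)=\tfrac12\int D^2\zeta_\kappa(h)\,\Delta_h^2Q\,dh .
$$
This gives $\int_{t_0}^t|D^2(\zeta_\kappa*Q)|\,ds\le C_M\e^{\beta/4}\kappa^{\gamma(t)-1}$. Hence $\zeta_\kappa*Q$ satisfies \eqref{Q2} for all $h$.

By \eqref{past}, and because $\gamma$ decreases, $V$ satisfies the same bound on the longer interval. Then \eqref{zyg} gives $\|X(t)-X(t_0)\|_{1,\gamma(t)}\le C_M\e^{\beta/4}$. For small $\e$ this proves the second line of \eqref{boot}.
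\end{proof}

\begin{proof}[Proof of existence in Theorem~\ref{t:main}]
Along a sequence $\kappa\to0$, $(X^\kappa,V^\kappa)$ converges locally uniformly to some $(X,V)$. The limit is a transversal $M$-motion satisfying \eqref{boot}. Since $\gamma(t)\ge5\beta/4$, interpolation shows that it is continuous in time with values in $C^{1,\beta}$.

For each $b$, the bound on the variation gives $A_b^\kappa\to A_b$ in $L^1$. Fix $a$. By \eqref{cone}, the Li\'enard--Wiechert field of $b$ along the trajectory of $a$ converges in $L^1(t_0,T)$ whenever $\uR>0$. These fields thus converge in measure with respect to $dm\,dt$. They are bounded by $C(R^\kappa)^{-2}$, which by Lemma~\ref{l:vol} is bounded in $L^{5/4}(dm\,dt)$. Vitali's theorem gives $G^\kappa(\cdot,a)\to G(\cdot,a)$ in $L^1$. As $|V^\kappa-V(t_0)-Q^\kappa|\le\kappa$, the limit satisfies \eqref{newton}.

The field is bounded by \eqref{bdd}. By Lemma~\ref{l:geom}, for each $a\in\mathcal B$ the function $\det DX(\cdot,a)$ vanishes at most once. So $\rho(t)$ is absolutely continuous for almost every $t$. The products in \eqref{VM} are therefore independent of the representative of $F$, and \eqref{VM} follows from \eqref{newton} by the chain rule.

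Finally, suppose that $\det DX_*(a_0)=0$. The derivative in Definition~\ref{d:simple}(3) is negative at $a_0$, because $\det D\bar X>0$ before $t_*$. If $\e$ is small and $\mathcal U$ is small in terms of $\e$, then \eqref{boot} gives $DX(T,a_0)=DX_*(a_0)+\e(DV_*(a_0)+O(\eta))$. This matrix has negative determinant when $\eta$ and $\e$ are small.
\end{proof}

\section{Uniqueness}\label{s:unique}

\begin{lemma}\label{l:unique}
Let $X,\tilde X$ be transversal $M$-motions which agree for $t\le t'$ and satisfy \eqref{newton} on $J=[t',T']$. If $|J|$ is small in terms of $M$, then $X=\tilde X$.
\end{lemma}

\begin{proof}
Constants depend on $M$. Put $\xi=\tilde X-X$. The motions $X^s=X+s\xi$, $0\le s\le1$, are transversal $M$-motions. Let $\delta$ be small, $\ell=\ell(\delta)$ and $\lambda\ge1$, and put
$$
\langle g\rangle=\int_Je^{-\lambda(t-t')}|g(t)|\,dt,\qquad q(a)=\langle\ddot\xi(\cdot,a)\rangle .
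$$
Then
\begin{equation}\label{q}
\sup_{u\le t}\big(|\dot\xi(u,a)|+\lambda|\xi(u,a)|\big)\le2e^{\lambda(t-t')}q(a).
\end{equation}
Write $\|\cdot\|$ for the norm of $L^2(dm)$. We estimate $\|q\|$ by subtracting the two equations \eqref{newton}. The changes in $L(V)$ and $F^{\rm in}$ contribute $C|J|q(a)$ to $q(a)$.

\emph{The field $F^K$.} Replace $K$ by $K_\delta=K(\cdot,v)*\zeta_\delta*\zeta_\delta$. By \eqref{mod} this costs $C\delta\ell$. The derivative in $s$ of the mollified field of $X^s$ at the particle $a$ is
$$
\Big(\int\nabla K_\delta\,dm\Big)\xi(a)+\int\partial_vK_\delta\,\dot\xi(b)\,dm-\int\nabla K_\delta\,\xi(b)\,dm,
$$
with the kernels evaluated at $(X^s(a)-X^s(b),V^s(b))$. By \eqref{mod} and \eqref{q}, the first term contributes $C\ell q(a)/\lambda$. The second contributes $C\iint(R^s)^{-2}q(b)\,dm\,dt$. By \eqref{iR} and Schur's test, this has norm at most $C|J|^{1/2}\|q\|$.

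For the third term, define $S:L^2(dm)\to L^2(J\times\RR^3)$ by
$$
Sg(t,x)=\int\zeta_\delta(x-X^s(t,b))\,g(b)\,dm .
$$
The kernel of $S^*S$ is at most $C\delta^{-3}|\{t\in J:R^s\le2\delta\}|$. Lemma~\ref{l:vol} and Schur's test give $\|S\|^2\le C\ell$.

Multiplying $K$ by a cutoff in $v$ and expanding in a Fourier series, we write $K(z,v)=\sum_{k\in\mathbb Z^3}e^{ik\cdot v}K_k(z)$ for $|v|\le v_0$. The $K_k$ are smooth away from $0$, homogeneous of degree $-2$, and rapidly decreasing in $k$ with all derivatives. Convolution with $\nabla K_k$ is thus a bounded Fourier multiplier $\mathcal K_k$, and the norms of these operators on $L^2$ are summable. Put
$$
u_k(t,x)=e^{-\lambda(t-t')}\int\zeta_\delta(x-X^s(t,b))\,e^{ik\cdot V^s(t,b)}\xi(t,b)\,dm .
$$
By \eqref{q}, $|u_k|\le2\lambda^{-1}Sq$. The third term contributes at most $\sum_kS^*|\mathcal K_ku_k|$, and this has norm at most $C\ell\|q\|/\lambda$.

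\emph{The field $F^W$.} Put $N(t)=e^{\lambda(t-t')}(q(a)+q(b))$. As functions of $s$, the quantities $\sigma,y,z$ in \eqref{W} have Lipschitz constant $CN/\lambda$. The two velocities have Lipschitz constant $CN$, and $|\partial_se|\le C|y|N$. Hence
$$
|\partial_sW^1|+|\partial_sH|\le C(R^s)^{-2}N .
$$
As above, the changes in $W^1$ and $H$ contribute $C|J|^{1/2}\|q\|$. What remains is
$$
\tilde H\,\ddot\xi(\tilde\sigma,b)+\tilde H\,\big(A_b(\tilde\sigma)-A_b(\sigma)\big),
$$
where $|\tilde H|\le C/\uR$ and $\uR$ is computed from $\tilde X$.

By \eqref{cone} and $\tilde\sigma\le t$, we have $\langle\ddot\xi(\tilde\sigma,b)\rangle\le Cq(b)$. This term vanishes unless $\uR\le2|J|$. For fixed $u$, the times at which $u$ lies between $\sigma$ and $\tilde\sigma$ form an interval. By \eqref{cone}, its length is at most $C$ times the value of $|\sigma-\tilde\sigma|$ at its left endpoint. Integrating against $|dA_b(u)|$ gives
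$$
\langle A_b(\tilde\sigma)-A_b(\sigma)\rangle\le C(q(a)+q(b))/\lambda .
$$
By \eqref{iU} and Schur's test, these two terms contribute $C(|J|^{1/2}+\lambda^{-1})\|q\|$.

\emph{Conclusion.} We have shown that
$$
\|q\|\le C\delta\ell+C\big(|J|^{1/2}+\ell/\lambda\big)\|q\| .
$$
Take $\lambda=4C\ell$, and $|J|$ so small that $C|J|^{1/2}\le1/4$ and $4C|J|<1$. Then $\|q\|\le2C\delta\ell$, and \eqref{q} gives $\|\xi(t)\|\le\delta e^{4C|J|\ell(\delta)}$. Letting $\delta\to0$, we find that $\xi=0$ where $m>0$. All the terms involving $q(b)$ or $\xi(b)$ now vanish. So the last displayed inequality holds with $q(a)$ in place of $\|q\|$, for every $a$, and $\xi=0$ everywhere.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{t:main}]
Let $X$ be the solution of Section~\ref{s:exist}, with its constant $M$, and let $\tilde X$ be any Lagrangian solution of class $\beta$ with the same datum. Let $t'$ be the last time up to which they agree, and suppose that $t'<T$.

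First let $t'\ge t_0$. By the margins in \eqref{boot} and continuity, $\tilde X$ is an $M'$-motion up to some $T'>t'$, for some $M'\ge M$. We must show that it is transversal. In Lemma~\ref{l:first} we have $C_M\e^{1/2}+Cr_*^\beta\le\eta/4$ by the choice of $\e$. Shorten $J=[t',T']$ so that also $C_{M'}|J|^{\beta/2}\le\eta/4$. Since $\Lip(V(t')-V_*)\le\eta/2$, that lemma and \eqref{newton} show that $\tilde X$ satisfies $(\mathrm T_{\delta_0})$, and that $(\mathrm T_{2\delta})$ implies $(\mathrm T_\delta)$. By induction $\tilde X$ is transversal. After shortening $J$ again, Lemma~\ref{l:unique} contradicts the choice of $t'$.

If $t'<t_0$, then $X(t')$ is a diffeomorphism. We repeat Section~\ref{s:sheets} on a short interval starting at $t'$, with $X(t')$ in place of $X_*$. All patches are now regular. The condition $(\mathrm T_\delta)$ enters only through \eqref{trans}, which concerns singular patches. Hence Lemma~\ref{l:unique} holds without it, and we reach the same contradiction.
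\end{proof}

\section{Examples of simple breaking}\label{s:ex}

\begin{proof}[Proof of Corollary~\ref{c:ex}]
We check Definition~\ref{d:simple}.

(1) We look for a radial solution with $B=0$. Let $r(t,r_0)$ be the radius of the shell which starts at radius $r_0$. While the shells keep their order, Gauss's law gives the radial field $(r_0^3-r^3)/(3r^2)$ on each moving shell. Conversely, the resulting ordinary differential equations define a smooth solution as long as $\partial r/\partial r_0>0$.

Write $r_0=1+\kappa y$ and $r=r_0+\kappa\xi$. The equation for $\xi$ depends smoothly on $(y,\kappa)$. At $\kappa=0$ it is $\ddot\xi=-\xi$, with $\xi(0)=0$ and $\dot\xi(0)=U(y)$. Thus $r$ is smooth for $t\le\pi/2$, and
$$
\partial r/\partial r_0\longrightarrow1+U'(y)\sin t\qquad\text{in }C^\infty\text{ as }\kappa\to0 .
$$
The limit first vanishes at a single point $(t,y)$, with $t<\pi/2$. There its derivative in $t$ is negative and its second derivative in $y$ is positive. The same is then true of $\partial r/\partial r_0$ for small $\kappa$. Since $\det D\bar X=(r/r_0)^2\,\partial r/\partial r_0$, the datum breaks simply.

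(2) Here $\bar X(t,a)=\nabla(|a|^2/2+tS(a))$. The minimum of the lowest eigenvalue of $\nabla^2S$ is negative, and we call it $-1/t_*$. The matrix $I+t\nabla^2S$ is positive definite for $t<t_*$. For $t=t_*$ it is positive definite outside a finite set. So $X_*$ is the gradient of a strictly convex function and is injective. At the exceptional points exactly one eigenvalue vanishes, and it does so to first order in $t$.
\end{proof}

\end{document}
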